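\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathbb O}
\newcommand{\Sph}{\mathbb S}
\newcommand{\OP}{\mathbb{OP}^2}
\newcommand{\KP}{\mathbb{KP}^2}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\ZZ}{\mathscr Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\W}{\mathsf W}
\newcommand{\A}{\mathsf A}
\newcommand{\CC}{\mathsf C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

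\begin{document}

\title{Polar foliations and positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a polar foliation of codimension at least two on a closed simply connected positively curved manifold is diffeomorphic to a polar foliation of a rank one symmetric space. No homogeneity is assumed. The main tool is a connection whose curvature is given by a four-form, which is nonzero only for the Cayley plane.
\end{abstract}

\maketitle

A singular Riemannian foliation $\F$ of a complete manifold $M$ is \emph{polar} if every point lies in a \emph{section}: a complete immersed submanifold of dimension $\operatorname{codim}\F$ that meets every leaf, always orthogonally. The orbits of a polar action of a connected group are the basic examples. The foliation by points is excluded throughout.

In positive curvature the homogeneous examples were classified by Fang, Grove and Thorbergsson \cite{FGT1,FGT2}:

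\begin{main}
Up to equivariant diffeomorphism, the only polar actions of cohomogeneity at least two on closed simply connected positively curved manifolds are those on rank one symmetric spaces.
\end{main}

Their proof covers the chamber system of the action by a spherical building. This can fail in type $\CC_3$, where the orbit space is a triangle with angles $\pi/2,\pi/3,\pi/4$. That case is the subject of \cite{FGT2}, and it also follows from the work of Kramer and Lytchak \cite{KL}. Both arguments rest on the isotropy groups of a chamber transitive group.

Many polar foliations have no such group. There are inhomogeneous ones of arbitrarily large codimension on complex projective spaces \cite{Do}, and there is one on the Cayley plane $\OP$ \cite{DMR}. The known rigidity results for foliations concern symmetric metrics. Thorbergsson \cite{Th} treated round spheres, and Lytchak \cite{Ly} compact symmetric spaces in codimension at least three. Codimension two was recently settled by Wiesendorf \cite{Wie}, and the foliations of $\OP$ were classified by Dom\'inguez-V\'azquez, Mendes and Radeschi \cite{DMR}. The last two papers use the symmetric curvature tensor in an essential way.

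We need neither a group nor a symmetric metric:

\begin{main}
Let $\F$ be a polar foliation of codimension at least two on a closed simply connected positively curved manifold $M$. Then there is a diffeomorphism from $M$ onto a compact rank one symmetric space which takes $\F$ to a polar foliation. If a compact group acts isometrically on $M$ and preserves every leaf, the diffeomorphism can be chosen so that the action remains isometric.
\end{main}

The last sentence shows that Theorem B contains Theorem A, which we do not use. The bound on the codimension is optimal, because of the cohomogeneity one examples in \cite{GWZ}. Since the irreducible foliations of codimension two on $\OP$ are homogeneous \cite{Wie,DMR}, we obtain in particular:

\begin{cor*}
If $\F$ is of type $\CC_3$, then up to diffeomorphism it is an isoparametric foliation of a sphere, a Hopf quotient of one, or the orbit foliation of $\mathsf{SU}(3)\cdot\mathsf{SU}(3)$ or $\mathsf{SO}(3)\cdot\mathsf G_2$ on $\OP$.
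\end{cor*}

Curvature enters only through two of its consequences. Call $\F$ \emph{spherical} if its leaf space is diffeomorphic, as an orbifold, to the quotient of a round sphere by a reflection group. Call it \emph{horizontally connected} if any two points are joined by a broken geodesic perpendicular to the leaves.

\begin{main}
The conclusions of Theorem B hold for every spherical, horizontally connected polar foliation of codimension at least two on a closed simply connected manifold.
\end{main}

For the proof we assemble the flat connections of all slices into one connection $D$ over a regular leaf. It is modelled on the geometry underlying Olmos' proof \cite{Ol} of Thorbergsson's theorem. If $D$ is flat, it develops $M$ onto a Hopf quotient of a sphere. Otherwise the codimension is two, and the curvature is a four-form. A loop space argument, based on Lytchak's horizontal metric \cite{Ly}, on Bott--Samelson cycles \cite{BS} and on Browder's work on fibrations of spheres \cite{Br}, shows that this form lives in dimension seven. We then identify it with the associator of the octonions.

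\section{Preliminaries}

Here we normalize the metric and fix notation. Let $M$ be closed and simply connected, and let $\F$ be polar of codimension $m\ge2$.

We use the following facts from \cite{Al1,Al2,AT}. The leaves are closed, and regular leaves have trivial normal holonomy. The leaf space is $\tilde\Sigma/\W$, where $\W$ is a reflection group on the universal cover $\tilde\Sigma$ of a section, and the mirrors correspond to the singular leaves. Near a point $p$ of a leaf $L$, the exponential map identifies $\F$ with the product of a plaque and an isoparametric foliation of the \emph{slice} $\nu_pL$. The sections of the slice are the tangent spaces of the sections through $p$.

Suppose that $M$ has positive curvature. Then $\F$ is horizontally connected by Wilking's theorem on dual foliations \cite{Wi2}. In particular there are singular leaves, so $\W\neq1$. A nontrivial reflection group on a closed simply connected positively curved manifold is equivariantly diffeomorphic to a linear one on a sphere \cite[Section 2]{FGT1}. Thus Theorem B follows from Theorem C, whose hypotheses we assume from now on.

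For actions, the next lemma is a special case of a theorem of Mendes \cite{Me}.

\begin{lem}[Round Sections]\label{round}
There is a metric for which $\F$ is polar, with the same sections, and the sections have curvature one.
\end{lem}

\begin{proof}
Fix an equivariant diffeomorphism $\psi:\tilde\Sigma\to\Sph^m$. We look for a metric that gives the leaves the same normal spaces as before and induces the pullback of the round metric on all sections. For such a metric the sections are totally geodesic, and every normal vector is tangent to one, so $\F$ is polar. These conditions are convex, so we may work near a point $p$.

In normal coordinates, $\psi$ is a germ $h$ of a diffeomorphism of a section of $\nu_pL$, equivariant under the Weyl group of the slice. By \cite{So} and the equivariant form of \cite{Sch}, $h=\sum h_i(\sigma)\operatorname{grad}\sigma_i$, where $\sigma=(\sigma_i)$ are basic invariants and the $h_i$ are smooth. The $\sigma_i$ extend to polynomials on $\nu_pL$ that are constant on the leaves \cite{Te}. Hence $h$, and likewise $h^{-1}$, extends smoothly to the slice and preserves each of its sections. On every slice along a plaque, pull back by this extension the round metric written in normal coordinates. Finally, declare the slices orthogonal to a complementary distribution tangent to the leaves.
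\end{proof}

By convexity, the new metric can be averaged over a compact group of isometries preserving each leaf. We use this metric from now on.

Let $\fa=\R^{m+1}$. Choose a unit normal $x$ of each mirror of $\W$, call it a \emph{root}, and write $x(\xi)=\ip x\xi$. Let $\Delta\subset\Sph^m$ be a chamber and $F$ a regular leaf. The sections through the points of $F$ give a smooth map
\[\Phi:F\times\Sph^m\to M,\]
where each $\Phi_f=\Phi(f,\cdot)$ is a totally geodesic local isometry. The group $\W$ acts on $F$ so that $\Phi(wf,w\xi)=\Phi(f,\xi)$.

The roots vanishing at a point $\xi$ form a \emph{subsystem} $\Psi$. The fibres of $\Phi(\cdot,\xi):F\to L_\xi$, where $L_\xi$ is the corresponding leaf, are the \emph{residues} of type $\Psi$. For generic $\eta\perp\xi$, the map $f\mapsto d\Phi_f(\eta)$ embeds a residue in its slice as an isoparametric submanifold. The manifold $M$ is $F\times\Delta$ with the residues collapsed.

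Residues of type $\{x\}$ are called \emph{$x$-panels}. They are unit spheres in their slices. Parallel transport along the mirror shows that neither they nor their metrics depend on $\xi$. Let $E_x$ be the Euclidean bundle tangent to the $x$-panels, and put $E_S=\bigoplus_{x\in S}E_x$ for a set $S$ of roots. The residues of type $\Psi$ have tangent bundle $E_\Psi$ and are generated by their panels. The action of $\W$ permutes the $E_x$ isometrically. By horizontal connectedness, any two points of $F$ are joined by a chain of panels.

\section{The connection and its curvature}

This section contains the tools used in all cases. Let $E=\bigoplus_xE_x$, of rank $N$, and let $\V=\fa\oplus E$ be the orthogonal sum. Vectors lying in a single $E_x$ are called \emph{pure}. The roots of pure vectors $X,Y,Z,U$ are denoted $x,y,z,u$. The complement of a set $S$ of roots is $S^c$.

Along a residue of type $\Psi$, the bundle $\fa\oplus E_\Psi$ is identified with the fixed vector space $\R\xi\oplus\nu_pL_\xi$. This gives a flat metric connection $D$ with
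\[D_X\eta=x(\eta)X\qquad(X\in E_x,\ \eta\in\fa).\]
By the formulas of Gauss and Weingarten, $D$ depends only on the Euclidean bundles $E_x$, and it is compatible with inclusions of subsystems. Since $m\geq2$, any two roots lie in a subsystem. So we obtain a metric derivative $D_X$ on all of $\V$, for all $X\in E$. For pure $X$ it preserves $V_x=\R x\oplus E_x$, and $E_{\Psi\setminus\{x\}}$ for every rank two subsystem $\Psi\ni x$.

In the same way, the Lie brackets on the residues define a bracket on sections of $E$. The sum $\rho:E\to TF$ of the inclusions preserves brackets. By Hermann's theorem, $\rho(E)$ is the tangent bundle of the equivalence classes generated by the panels. There is only one class, so $\rho$ is onto. Put
\[\K=\ker\rho,\qquad\kappa=\operatorname{rank}\K,\qquad\text{so that}\quad\dim M=N+m-\kappa .\]
The formula $\nabla_XK=[X,K]$ defines a derivative on $\K$. For $K\in\K$, the operator $J_K=D_K$ is a skew endomorphism of $\V$. Define $\beta:\V\times\V\to\K^*$ and forms $g_{\xi\eta}$ on $\K$ by
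\[\beta(U,U')(K)=\ip{J_KU}{U'},\qquad g_{\xi\eta}(K,K')=\ip{J_K\xi}{J_{K'}\eta}=\sum_xx(\xi)x(\eta)\ip{K_x}{K'_x}.\]
We write $\K\xi=\{J_K\xi:K\in\K\}$. For $X\in E$ let $\bar X=\ip X\cdot\in\K^*$, so that $\beta(\xi,X)=x(\xi)\bar X$ for pure $X$. Since $\K\cap E_\Psi=0$, the form $g_{\xi\xi}$ is positive definite for $\xi\neq0$, and
\begin{equation}\label{span}
\bar E_{\Psi^c}=\K^*\quad\text{for every subsystem }\Psi .
\end{equation}

The curvature $R(X,Y)=[D_X,D_Y]-D_{[X,Y]}$ and the Jacobiator $\mathcal J(X,Y,Z)=\sum_{\rm cyc}[[X,Y],Z]$ are tensors, and $\mathcal J$ takes values in $\K$. The Jacobi identity for the operators $D_X$ reads
\begin{equation}\label{B}
\sum_{\rm cyc}\big([D_X,R(Y,Z)]-R([X,Y],Z)\big)=J_{\mathcal J(X,Y,Z)}.
\end{equation}
Since slices are flat, $R(X,Y)$ kills $\fa$. Moreover $R(X,Y)Z$ and $\mathcal J(X,Y,Z)$ vanish if $x,y,z$ lie in a subsystem. In particular, \emph{$R=0$ unless $m=2$ and the roots span $\fa$}. We also note that
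\begin{equation}\label{DJ}
[D_X,J_K]=J_{\nabla_XK}+R(X,K).
\end{equation}

Along an $x$-panel, $D$ trivializes $\V$, and the root $x$ becomes the position vector $\zeta$ of the unit sphere in $V_x$. By \eqref{DJ}, if $K$ is parallel then $J_K$ is constant on $V_x\oplus x^\perp$. In particular $\nabla$ trivializes $\K$ along the panel.

\begin{lem}[Continuation]\label{cont}
If a linear relation among the forms $g_{\xi\eta}$, or an inequality $\dim\bar E_S\le s$, holds on a nonempty open subset of $F$, then it holds everywhere.
\end{lem}

\begin{proof}
Along a panel, the $E_y$ are eigenspaces of shape operators that depend linearly on $\zeta$ and have constant eigenvalues. So the components of a parallel $K$ are analytic in $\zeta$. Hence the interior of the set where the condition holds is a union of panels.
\end{proof}

In the rest of this section $m=2$, the roots span $\fa$, and $[xyz]=\det(x,y,z)$.

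\begin{prop}[Four-Form]\label{form}
There is a section $\omega$ of $\bigwedge^4\K$ such that, for pure $X,Y,Z$ and all $U,U'\in\V$,
\begin{align*}
\ip{R(X,Y)U}{U'}&=\omega\big(\bar X,\bar Y,\beta(x\times y,U),\beta(x\times y,U')\big),\\
\mathcal J(X,Y,Z)&=-[xyz]^2\,\omega(\bar X,\bar Y,\bar Z,\cdot).
\end{align*}
In particular $R=0$ if $\kappa\le3$.
\end{prop}

\begin{proof}
For pure vectors with $[xyz]\ne0$, put $\omega(X,Y,Z,U)=-\ip{\mathcal J(X,Y,Z)}U/[xyz]^2$. Applying \eqref{B} to $x\times y\in\fa$ gives
\[\ip{R(X,Y)Z}U=[xyz][xyu]\,\omega(X,Y,Z,U).\]
Since $R(X,Y)$ is skew, $\omega$ is well defined and alternating on pure quadruples whose roots span $\fa$. It remains to see that it comes from a form on $\K^*=E/\K^\perp$.

Fix $X,Y$ with $x\ne y$, and let $\Psi\ni x,y$. The skew form $\omega(X,Y,\cdot,\cdot)$ on $E_{\Psi^c}$ kills $\K^\perp\cap E_{\Psi^c}$. By \eqref{span} it defines $\omega_{XY}\in\bigwedge^2\K$, and $\omega_{XY}(\bar Z,\bar U)=\omega(X,Y,Z,U)$ whenever $z\notin\Psi$.

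Next, $\omega_{XY}(\bar Z,\cdot)=-\omega_{XZ}(\bar Y,\cdot)$ for $y,z\neq x$. This is clear if $[xyz]\ne0$. Otherwise we test it on vectors $U$ with $u\notin\Psi$, which suffices by \eqref{span}. So, by \eqref{span} again, the $\omega_{XY}$ come from a three-form $\omega_X\in\bigwedge^3\K$. Finally $\omega_X(\bar Y,\cdot)=-\omega_Y(\bar X,\cdot)$. This is clear for $x\ne y$, and for $x=y$ we test it on vectors $Z$ with $z\neq x$. Thus the $\omega_X$ come from a four-form.
\end{proof}

We often omit the bars on the arguments of $\omega$. Two formulas for derivatives will be needed in Section~\ref{exc}.

\begin{lem}[Bianchi]\label{bianchi}
Let $\mathcal R\subset\K^*$ be spanned by smooth local sections that lie in the kernel of $\omega$ and are parallel along $x$-panels. Put
\[\mathcal M=\{U\in\V:\beta(\xi,U)\in\mathcal R\text{ for all }\xi\perp x\},\qquad\mu=\beta(x,\cdot).\]
Then for $X\in E_x$, $U,U'\in\mathcal M$ and $c,e\in\K^*$,
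\begin{multline*}
(\nabla_X\omega)(c,e,\mu U,\mu U')+\omega(c,e,\beta(X,U),\mu U')+\omega(c,e,\mu U,\beta(X,U'))\\
=-\omega(\bar X,c,e,\beta(U,U')).
\end{multline*}
\end{lem}

\begin{proof}
Evaluate \eqref{B} on $U,U'$, for pure $Y,Z$. The form $\omega$ vanishes if one argument is in $\mathcal R$, and $\nabla\omega$ vanishes if two are. So the three terms in which $X$ is an argument of $R$ do not contribute.

Extend $U,U'$ to be parallel along the $x$-panel. They remain in $\mathcal M$, and $\nabla_X(\mu U)=\beta(X,U)$. For arbitrary $Y,Z\in E$,
\[\ip{R(Y,Z)U}{U'}=\omega(Y\diamond Z,\mu U,\mu U'),\qquad Y\diamond Z=\sum_{y,z}[xyz]^2\,\bar Y_y\wedge\bar Z_z.\]
Now $Y\diamond Z$ is a fixed combination of products $\beta(\xi,D_Y\eta)\wedge\beta(\xi',D_Z\eta')$ with $\xi,\eta,\xi',\eta'\perp x$. Moreover $\nabla_X\beta(\xi,D_Y\eta)=\beta(\xi,D_{[X,Y]}\eta)$. Hence $\nabla_X(Y\diamond Z)=[X,Y]\diamond Z+Y\diamond[X,Z]$. The remaining terms of \eqref{B} therefore give $[xyz]^2$ times the asserted identity, with $c=\bar Y$ and $e=\bar Z$. By \eqref{span}, the $\bar Y\wedge\bar Z$ with $[xyz]\neq0$ span $\bigwedge^2\K^*$.
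\end{proof}

Let $\Psi$ be a rank two subsystem with unit normal $v$. On pure vectors with three distinct roots in $\Psi$, define
\[\theta(X,Y,Z)=\ip{D_XY}Z/([vxy][vxz]).\]
This is alternating by the Codazzi equation. Let $D^0$ be the derivative obtained by projecting $D$ to each $E_y$.

\begin{lem}[Slice Variation]\label{var}
For pure $U$ with $u\notin\Psi$ we have $D^0_U\theta=u(v)^2\,\omega(U,\cdot,\cdot,\cdot)$. If all slices of type $\Psi$ are congruent to one homogeneous model, then the restriction of $\omega(c,\cdot,\cdot,\cdot)$ to such triples is tangent to the $\prod_{x\in\Psi}\mathsf O(E_x)$-orbit of $\theta$, for every $c\in\K^*$.
\end{lem}

\begin{proof}
The $E_x$-component of $[U,X]$ is $D^0_UX$, as one sees from $R(U,X)\xi=0$ with $\xi\perp u$. The other components of $[U,X]$, $D_UY$ and $D_UZ$ lie in $E_{\Psi^c}$ and do not contribute to $\ip{R(U,X)Y}Z$. So this expression is the $D^0_U$-derivative of the tensor $\ip{D_XY}Z$. It also equals $[uxy][uxz]\,\omega(U,X,Y,Z)$, and $[uxy]=u(v)[vxy]$. The last claim follows from \eqref{span}.
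\end{proof}

\section{Two recognition criteria}

In both criteria we construct a smooth map $\Theta:F\times\Sph^m\to M'$ with the following properties. Each $\Theta_f$ is a totally geodesic local isometry, orthogonal to $d\Theta(TF)$. The map $\Theta(\cdot,\xi)$ is constant on the residue over each $p\in L_\xi$. Along that residue the differentials $d\Theta_f$ are restrictions of a single linear map $\Theta'_p$ on $\nu_pL_\xi$.

Such a map descends to $\bar\Theta:M\to M'$. Near each leaf $\bar\Theta\circ\exp=\exp\circ\,\Theta'$, so $\bar\Theta$ is smooth. If it is a diffeomorphism, then the images of the sections are totally geodesic, and their tangent spaces fill the normal spaces of the image leaves. So the image foliation is polar.

\begin{prop}[Flat Criterion]\label{flat}
If $R=0$, then $(M,\F)$ is diffeomorphic to the quotient of an isoparametric foliation of a round sphere by a Hopf action of $1$, $\mathsf S^1$ or $\mathsf S^3$.
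\end{prop}

\begin{proof}
Consider the bundle of isometries $\phi:\V_f\to V=\R^{N+m+1}$. Each $X\in E$ has a $D$-horizontal lift, along which $\phi(\eta)$ has derivative $\phi(D_X\eta)$. These lifts form a distribution of rank $N$, which is involutive because $R=0$. Let $P$ be a leaf. It maps onto $F$, and its stabilizer $H\subset\mathsf O(V)$ is simply transitive on the fibres.

For regular $\eta$, the map $\phi\mapsto\phi(\eta)$ immerses $P$ as a complete isoparametric submanifold, with normal spaces $\phi(\fa)$ and Weyl group $\W$. By \cite{Te} it covers a compact embedded one. The fundamental group of the latter is normally generated by its one-dimensional curvature spheres, since $V$ is simply connected. These lift to closed curves, because $D$ has trivial holonomy along panels. So $P$ is embedded, and $P$ and $H$ are compact.

Along a residue of $P$, the restriction of $\phi$ to the corresponding slice of $M$ is constant. Hence the residues of $P$ project bijectively to those of $F$. If $h\in H$ fixes $\phi(\xi)$, then $\phi$ and $h\phi$ lie in one residue and have the same image in $F$, so $h=1$. Thus $H$ acts freely on the unit sphere $\Sph(V)$.

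The map $\Theta(f,\xi)=H\phi(\xi)$ has the properties listed above and induces a bijection $M\to\Sph(V)/H$. This is a submersion, because $\phi(\xi^\perp\oplus E)$ is the tangent space of the sphere. So it is a diffeomorphism. As $M$ is simply connected, $H$ is connected, and a connected group acting freely and linearly on a sphere acts by a Hopf action.
\end{proof}

\begin{prop}[Cayley Criterion]\label{cayley}
Suppose that $m=2$, that the roots span $\fa$, and that
\begin{equation}\label{cliff}
\kappa=7,\qquad N=21,\qquad g_{\xi\eta}=\ip\xi\eta\,g\quad\text{for a metric $g$ on }\K .
\end{equation}
Then $(M,\F)$ is diffeomorphic to a polar foliation of $\OP$.
\end{prop}

\begin{proof}
\emph{The octonions.} Identify $\K$ with $\K^*$ by $g$. This metric is parallel, since along $x$-panels $g_{\xi\xi}$ is parallel for $\xi\perp x$. The map $K\otimes\xi\mapsto J_K\xi$ is an isometry from $\K\otimes\fa$ onto $E$, and a pure $X$ corresponds to $\bar X\otimes x$.

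Differentiating \eqref{cliff} along a pure $X$ gives
\[x(\xi)\ip{J_KX}{J_{K''}\eta}+x(\eta)\ip{J_K\xi}{J_{K''}X}=0.\]
Take $\xi=x$, and $\eta=x$ or $\eta\perp x$. It follows that $t_{\xi\eta}(K,K',K'')=\ip{J_KJ_{K'}\xi}{J_{K''}\eta}$ is skew in $K,K''$. It also changes sign if we exchange both $K',K''$ and $\xi,\eta$. A tensor that is skew in its first and third arguments and symmetric in its last two vanishes. So $t_{\xi\eta}$ is symmetric in $\xi,\eta$ and alternating. Now $R(K,K')\xi=0$ gives $2t_{\xi\eta}(K,K',K'')=\ip\xi\eta\,g([K,K'],K'')$.

Make $\OO=\R\oplus\K$ a unital algebra by $KK'=-g(K,K')+\frac12[K,K']$. Then $\V=\OO\otimes\fa$, and $J_K$ is left multiplication by $K$. Since $\sum_x\bar K_x\otimes xx^T=K\otimes1$, Proposition \ref{form} gives $R(a,b)=2\omega(a,b,\cdot,\cdot)\otimes1$ for $a,b\in\K$. That is,
\[a(bc)-b(ac)-(ab-ba)c=2\omega(a,b,c,\cdot)\qquad(a,b,c\in\K).\]
Putting $c=a$ yields $(ba)a=-|a|^2b$. So $\OO$ is a normed algebra, hence the octonions. Moreover $\omega(a,b,c,\cdot)=-(a,b,c)$, where $(a,b,c)=(ab)c-a(bc)$.

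\emph{A flat connection.} View $\V$ as a bundle of octonionic row vectors. Then
\[D_XU=\nabla_XU+U\vartheta_X,\qquad\vartheta_X=\sum_x\bar X_x\,xx^T.\]
Let $X,Y$ be pure, and put $a=\bar X$, $b=\bar Y$, $P=xx^T$, $Q=yy^T$. We record three facts.
\begin{itemize}
\item The $\nabla_X$-derivative of the product of $\OO$ is $-(a,\cdot,\cdot)$. This is \eqref{DJ} on $\OO\otimes x^\perp$.
\item The curvature of $\nabla$ is $-\mathcal J(X,Y,\cdot)=-(1-\operatorname{tr}PQ)\,(a,b,\cdot)$.
\item $\nabla_X\vartheta_Y-\nabla_Y\vartheta_X-\vartheta_{[X,Y]}=[aP,bQ]$, because $R(X,Y)$ kills $\fa$.
\end{itemize}
On the bundle $\mathcal A$ of Hermitian $3\times3$ matrices over $\OO$, put
\[D^{\mathcal A}_XA=\nabla_XA-[\vartheta_X,A].\]
This vanishes for $X\in\K$, since then $\vartheta_X=X\cdot1$. So it is an ordinary connection over $F$. It preserves the Jordan product. Indeed, $\nabla_X-\frac13[a,\cdot]$ preserves the product of $\OO$, by the identity $[a,bc]=[a,b]c+b[a,c]-3(a,b,c)$, and the traceless skew-Hermitian matrix $a(P-\frac13)$ acts on $\mathcal A$ as a derivation.

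Evaluate the curvature of $D^{\mathcal A}$ on $cS$, where $S$ is a real matrix, and put $\tau=(a,b,c)$. By the third fact, only multiples of $\tau$ remain, so we may assume that $c$ is imaginary and $S$ is skew. The curvature of $\nabla$, the derivative of the product, and the failure of the Jacobi identity for matrices contribute, in this order,
\[-(1-\operatorname{tr}PQ)\,\tau S+\tau\big((P+Q)S+S(P+Q)\big)-\tau\textstyle\sum PQS.\]
The last sum is over the six orderings of $P,Q,S$. The total is zero by the polarized Cayley--Hamilton identity.

As $M$ is simply connected, $\pi_1(F)$ is normally generated by the one-dimensional panels. Along such a panel, with $|X|=1$, left and right multiplication by $a$ are parallel commuting complex structures. So the holonomy $\exp(2\pi[aP,\cdot])$ is trivial. Thus $D^{\mathcal A}$ identifies all fibres of $\mathcal A$ with a single Albert algebra, whose primitive idempotents form $\OP$.

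\emph{The diffeomorphism.} Put $\Theta(f,\xi)=\xi\xi^T\in\mathcal A_f$ and $\Theta'(U)=U^*\xi^T+\xi U$. Each $\Theta_f$ parametrizes a totally geodesic $\mathbb{RP}^2$. We have $D^{\mathcal A}_X\Theta=x(\xi)\Theta'(X)$, which is orthogonal to the real matrices. If $x(\xi)=0$, then also $D^{\mathcal A}_X\Theta'(U)=\Theta'(D_XU)$. So $\Theta$ has the properties listed above. The image of $d\bar\Theta$ contains $\Theta'(\xi^\perp\oplus E)$, which has dimension $16=\dim M$. Hence $\bar\Theta$ is a covering of $\OP$, and so a diffeomorphism.
\end{proof}

\section{Outline of the classification}

The remaining sections prove the following alternative.

\begin{thm}\label{alt}
If $R$ does not vanish identically, then \eqref{cliff} holds.
\end{thm}

Together with Propositions \ref{flat} and \ref{cayley}, this gives the diffeomorphism of Theorem C. An isometry of $M$ preserving each leaf also preserves $D$. In the flat case it takes $P$ to a translate by an element of $\mathsf O(V)$ normalizing $H$. In the Cayley case it acts by an automorphism on the parallel sections of $\mathcal A$. In both cases it becomes an isometry of the model, which completes the proof of Theorem C.

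From now on $R\not\equiv0$. Then $m=2$, the chamber $\Delta$ is a triangle, $\omega\not\equiv0$ and $\kappa\ge4$. By M\"unzner \cite{Mu} no angle of $\Delta$ is $\pi/5$. So $\W$ is reducible, or of type $\A_3$ or $\CC_3$. Section \ref{red} treats the reducible case. Section \ref{irr} excludes $\A_3$ and leaves two sets of multiplicities in type $\CC_3$. These are treated in Section \ref{exc}.

\section{Reducible Weyl groups}\label{red}

As in the reducible case of \cite{FGT1}, the point is to recognize a Hopf fibration. We use the theorem of Gromoll--Grove and Wilking \cite{GG,Wi1}: a Riemannian submersion of a round sphere, with connected fibres and with base and fibres of positive dimension, is congruent to a Hopf fibration.

\begin{prop}
If $\W$ is reducible, then \eqref{cliff} holds.
\end{prop}

\begin{proof}
There is a root $x$ orthogonal to the set $\Psi$ of all other roots. The splitting $\V=V_x\oplus V'$, with $V'=x^\perp\oplus E_\Psi$, is preserved by $D$. In particular $g_{x\xi}=0$ for $\xi\perp x$.

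The preimage $B$ of the side of $\Delta$ lying in $x^\perp$ is a submanifold of positive dimension. The slice at a point of the vertex leaf $L_x$ is $V'$, and geodesics of length $\pi/2$ map its unit sphere to $B$. At the point $\xi\in x^\perp\subset V'_f$, the differential of this map is onto and has kernel $\K\xi$, because $TF=E/\K$.

If $Y\in E_\Psi$ is parallel along an $x$-panel, then $[E_x,Y]\subset E_x$ there, so $Y$ has constant image in $TB$. The subspace $\K\xi$ is parallel along the panel too. Hence the quotient metric on $TB$ depends only on the point of $B$. This follows first over the interior of the side, and then everywhere by continuity. So $\Sph(V')\to B$ is a Riemannian submersion with fibres of dimension $\kappa\ge4$. After lifting to the universal cover of $B$, it is the Hopf fibration $\Sph^{15}\to\Sph^8$. Thus $\kappa=7$ and $\dim E_\Psi=14$.

In the same way, each $x$-panel maps to $L_x$ by a Riemannian submersion. Its fibres are spanned by the Killing fields $J_K|V_x$. The octonionic Hopf fibration has no vertical Killing field, since its symmetry group $\mathsf{Spin}(9)$ acts almost effectively on the base. So $L_x$ is a point, $\dim E_x=7$ and $N=21$.

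The Hopf fibre through a regular unit vector $\xi\in x^\perp$ is now an $x$-panel. It carries two unit round metrics, $g_{\xi\xi}$ and the panel metric $g_{xx}$. The basic horizontal fields along it come from fields $Y\in E_\Psi$ that are parallel along the panel. For these, $[Y,X]=D_YX$ for $X\in E_x$, so their flows preserve the panel metric. The local holonomy group of the Hopf fibration acts on the fibre as $\mathsf{SO}(8)$. So the two metrics are proportional, and therefore equal.
\end{proof}

\section{Irreducible Weyl groups}\label{irr}

Let $\W$ be of type $\A_3$ or $\CC_3$. Denote the vertices of $\Delta$ by $q,r,t$, with angles $\pi/2$ at $r$ and $\pi/3$ at $t$. By Cartan's classification, the slice at $t$ has multiplicity $d\in\{1,2,4,8\}$, and its focal manifolds are projective planes $\KP$ with $\dim\mathbb K=d$. In type $\CC_3$, let $k$ be the multiplicity of the mirrors $e_i^\perp$. Then $N=6d$ or $N=6d+3k$, respectively. Put $Q=L_q$ and $n=\dim M=N+2-\kappa$.

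\begin{prop}\label{dim}
The type is $\CC_3$, with $\kappa=7$, $N=21$ and $(d,k)=(1,5)$ or $(2,3)$. Moreover $\dim Q=2d$, and the projection to $Q$ of a residue at $t$ has rank $2d$ at some point.
\end{prop}

The idea is to find the fibre of the Hopf fibration over $M$, even though this fibration need not exist.

Let $\mathscr C$ be $M$ with the length metric defined by horizontal paths. It is a complete spherical complex made of the triangles $\Phi_f(\Delta)$. Its links are generalized polygons, by \cite{Im} in the case of angle $\pi/4$, so it is locally CAT(1); see \cite[Section 6]{Ly}. Its metric is lower semicontinuous on $M\times M$. Indeed, a geodesic of bounded length is covered by a bounded chain of adjacent triangles, and such chains form compact spaces.

We use the following theorem of Alexander and Bishop \cite{AB}, \cite[Chapter 9]{AKP}. Let $\ell<\pi$. A local geodesic issuing from a point $o$ has a unique continuous continuation when its end point moves along a path, as long as the lengths remain at most $\ell$. The Lipschitz constant of this family is bounded in terms of $\ell$ and that of the path, and the length changes no faster than the end point moves. In particular, every path from $o$ of length at most $\ell$ has a \emph{straightening}, which depends continuously on the path in the topology of $\mathscr C$.

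Choose a vertex $o$ of $\mathscr C$, of type $q$ for $\A_3$ and of type $t$ for $\CC_3$. In both cases the antipodal type is $t$. Consider the following compact manifolds of edge paths from $o$ to $Q$.
\begin{itemize}
\item For $\A_3$, $\ZZ_0$ is the constant path and $\ZZ$ consists of the paths of type $qrq$.
\item For $\CC_3$, $\ZZ_0\cong\KP$ consists of the edges $tq$, and $\ZZ$ of the paths of type $trtq$.
\end{itemize}
The first edge fibres $\ZZ$ over $\KP$. The fibre is $\Sph^d$, respectively a $\KP$-bundle over $\Sph^k$. So $\dim\ZZ$ is $3d$, respectively $4d+k$, and in both cases $\dim\ZZ=\dim Q+\kappa$.

Unfolding into $\Sph^2$ shows that every local geodesic from $o$ to $Q$ of length less than $\pi$ lies in $\ZZ_0$ or in $\ZZ$. A path in $\ZZ$ fails to be a local geodesic exactly if its first two edges coincide or, for $\CC_3$, its last two edges lie in a triangle. Call such paths \emph{folded}, and let $\ZZ'$ be the set they form. Straightening is a map $\ZZ'\to\ZZ_0$, visibly continuous for the manifold topologies. Thus the local geodesics in question form a compact ANR
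\[\hat Q=\ZZ\cup_{\ZZ'}\ZZ_0 .\]

\begin{lem}[Fibration]\label{fib}
The end point map $\hat Q\to Q$ is a fibre bundle. Its fibre $\Lambda$ has the homotopy type of a finite complex of dimension at most $\kappa$.
\end{lem}

\begin{proof}
In $\Sph^2$, all points on edges of type $qr$ are within some distance $\ell<\pi$ of $o$. So continuation along an edge path $c$ of type $qrq\cdots q$ is always possible, and it gives a bijection between the fibres over the ends of $c$.

We claim that this transport is jointly continuous. By compactness it suffices to show that its graph is closed. Suppose that $c_i$ transports $z_i$ to $z_i'$, and that $c_i\to c$, $z_i\to z$ and $z'_i\to z'$, the last two in $\ZZ\sqcup\ZZ_0$. Then $z_i$ is joined to $z_i'$ by a homotopy of paths of length at most $\ell$ whose end points run along $c_i$. These homotopies are uniformly Lipschitz as maps into $\mathscr C$. A subsequence converges uniformly in $M$. By semicontinuity, the limit is again a Lipschitz homotopy in $\mathscr C$ of paths of length at most $\ell$. Straightening it shows that $c$ transports $z$ to $z'$.

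Since $\rho$ is onto, the points near a given $f\in F$ are reached from $f$ by a smooth family of chains of panels. These give continuous families of edge paths $c$, and hence local trivializations. So $\Lambda$ is a compact ANR. Over a common regular value of $\ZZ\to Q$ and $\ZZ_0\to Q$, it is a union of two manifolds of dimension at most $\kappa$. The last claim now follows from \cite{We}.
\end{proof}

\begin{lem}[Loop Space]\label{loop}
There is an $N$-connected map $\Lambda\to\Omega M$.
\end{lem}

\begin{proof}
The space $\mathcal P$ of paths in $M$ from $o$ to $Q$ fibres over $Q$ with fibre $\Omega M$. The critical points of the energy are geodesics normal to $Q$, so they lie in sections. They are the paths in $\ZZ_0$, the manifold $\ZZ_1\cong\KP$ of paths in $\ZZ$ without corners, and geodesics longer than $\pi$.

Follow such a geodesic starting from $Q$. Its $Q$-Jacobi fields come from moving the section and from turning the geodesic within its section. Before time $\pi$ they vanish only where the geodesic crosses mirrors, and each mirror crossed contributes its multiplicity. By time $\pi$ every mirror not containing $q$ has been crossed. At time $\pi$ the whole normal sphere of $Q$ is focalized, since $q$ and $-q$ have the same residues. So geodesics longer than $\pi$ have index at least $N+1$, and the inclusion of the sublevel set $\mathcal P'$ of energy at most $\pi^2$ is $N$-connected. The same count shows that $\ZZ_0$ and $\ZZ_1$ are nondegenerate, and that $\ZZ_1$ has index $\dim\ZZ-\dim\ZZ_1$.

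The set $\ZZ\setminus\ZZ'$ is an open disc bundle over $\ZZ_1$, and $\ZZ\setminus\ZZ_1$ deformation retracts to $\ZZ'$. As in \cite{BS}, rounding off corners turns a neighbourhood of $\ZZ_1$ in $\ZZ$ into a negative disc bundle, and pushes the rest of $\ZZ$ below the critical level. Folded paths can be shortened continuously to their straightenings, with fixed end points. This is clear for each of the two kinds of folding. Where both occur, the two homotopies take place in a single convex triangle and can be matched.

We obtain a map to $\mathcal P'$, over $Q$, from the union of $\ZZ$ and the mapping cylinder of $\ZZ'\to\ZZ_0$. This union is homotopy equivalent to $\hat Q$ over $Q$. The map identifies the disc bundles attached along $\ZZ_1$, and on both sides the remaining part retracts to $\ZZ_0$. So it is a homotopy equivalence. Now compare the fibres over $Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dim}]
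By the two lemmas, $H^i(\Omega M)=0$ for $\kappa<i\le N$. This is a gap of $n-2$ consecutive degrees. Recall that $H^*(\Omega M;\Q)$ is a free graded commutative algebra. Its generators are those of the minimal model of $M$, with degrees lowered by one. An even generator of degree at most $n-2$ would have a power in the gap. So the minimal model has no odd generators of degree less than $n$, and $M$ has no rational cohomology in odd degrees less than $n$.

We first show that $2\kappa\le N$. In type $\A_3$ this holds because $\kappa\le3d$. In type $\CC_3$ it suffices to show that $\dim Q\ge d$.

Suppose that $d\geq2$. Up to homotopy, $\mathcal P$ arises from $\KP$ by attaching cells of dimension at least $2d+k$. Hence $(M,Q)$ is $d$-connected and $H_{d+1}(M,Q)=\Z$. If $\dim Q<d$, then $H_{d+1}(M)=\Z$, and $d+1<n$ is odd. This is a contradiction.

Suppose that $d=1$ and that $Q$ is a point. Then the leaf over the open side $qt$ is a focal manifold of the slice at $q$, so its total $\Z_2$-Betti number is $4$ \cite{Mu}. It also fibres over $L_t$ with fibre $\mathbb{RP}^2$. The class $w_1$ of the vertical bundle generates the cohomology of the fibre. By the Leray--Hirsch theorem the total Betti number is divisible by $3$, again a contradiction.

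Since $2\kappa\le N$, the loop product deforms into $\Lambda$, so $\Lambda$ is a connected finite $H$-space. Its rational cohomology is an exterior algebra. Therefore the minimal model of $M$ has no odd generators of degree at most $N+1$. It follows that polynomials in the even generators of degree at most $N+1$ inject into $H^*(M;\Q)$ up to degree $N+2=n+\kappa$. Such generators exist, as $H^n(M;\Q)\ne0$. Each has degree greater than $\kappa$, since otherwise one of its powers would have degree in $(n,n+\kappa]$. As $\dim\Lambda\le\kappa$, we conclude that $\Lambda$ is a rational $\kappa$-sphere.

By Browder \cite{Br}, a connected finite $H$-space that is a rational sphere has the homotopy type of $\Sph^1$, $\Sph^3$, $\Sph^7$, $\mathbb{RP}^3$ or $\mathbb{RP}^7$. So $\kappa=7$. The path fibration now shows that $H^*(M;\Z_3)$ is a truncated polynomial algebra on a class $y$ of degree $8$. We have $y^3=P^4y=P^1P^3y=0$, since $P^3y$ has degree $20$. So $n$ is $8$ or $16$. As $N=n+5\geq2\kappa$, we get $N=21$. This excludes $\A_3$ and gives $2d+k=7$ and $\dim Q=2d$.

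Finally, $\ZZ_0\to\mathcal P$ is $6$-connected and $\Omega M$ is rationally $6$-connected. So $\ZZ_0\to Q$ is nonzero on $\pi_2\otimes\Q$ if $d=1$, and on $H_4(\,\cdot\,;\Q)$ if $d=2$. It is therefore onto, and Sard's theorem gives the last claim.
\end{proof}

\section{The exceptional multiplicities}\label{exc}

It remains to prove the third condition of \eqref{cliff} for the multiplicities $(d,d,k)=(1,1,5)$ and $(2,2,3)$. The roots are $e_i$, $(e_i-e_j)/\sqrt2$ and $(e_i+e_j)/\sqrt2$. Denote their bundles by $E_i$, $A_{ij}$ and $B_{ij}$, and write $g_{ij}=g_{e_ie_j}$.

The last claim of Proposition \ref{dim} says that, at some point, no $K\ne0$ has vanishing components in $E_1$, $B_{12}$ and $B_{13}$. By Lemma \ref{cont} and the action of $\W$, there is an open dense set $F_0$ on which
\begin{equation}\label{GT}
E_i\oplus A_{ij}\oplus A_{il}\to\K^*\quad\text{is an isomorphism for }\{i,j,l\}=\{1,2,3\},
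\end{equation}
and on which the same holds with either $A$ replaced by $B$.

\begin{lem}[Kernel]\label{ker}
At a point of $F_0$ where $\bar E_1,\bar E_2,\bar E_3$ lie in the kernel of $\omega$, we have $\omega=0$.
\end{lem}

\begin{proof}
For $d=1$, $\bar E_1$ has codimension two. Let $d=2$ and suppose $\omega\ne0$. Then the kernel is $\bar E_1=\bar E_2$, and $\omega$ is a volume form on $\bar A_{12}\oplus\bar A_{13}$. In the slice at $t$, $\theta$ is a multiple of $\Re(XYZ)$ in suitable complex coordinates on $A_{12},A_{13},A_{23}$. By Lemma \ref{var}, $\omega(X,Y,Z,\cdot)=0$ whenever $XYZ$ is real. So $\bar Z\in\R\bar X+\R\bar Y$ modulo the kernel. Replacing $(X,Y)$ by $(iX,-iY)$ shows that $\bar Z\in\bar E_2$, contrary to \eqref{GT}.
\end{proof}

\begin{lem}[Complex Structure]\label{cx}
Let $\mathcal R,\mathcal M,\mu$ be as in Lemma \ref{bianchi}, with $x=e_3$. Assume that $g_{13}$ and $g_{23}$ vanish everywhere on the annihilator $\mathcal R^\perp\subset\K$. Let $X\in E_3$ and $u=\bar X$, and suppose that $\gamma=\omega(u,\cdot,\cdot,\cdot)$ is nonzero. Then $\ker\gamma=\R u$, and $\gamma$ is the real part of a complex volume form on $\K^*/\R u\cong\C^3$. The map $\mu U\mapsto\beta(X,U)$, for $U\in\mathcal M$, induces an operator on this space without real eigenvalues.
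\end{lem}

\begin{proof}
Let $|X|=1$. Since $\mathcal M\supset\mathcal R^\perp e_3$, the map $\mu:\mathcal M\to\K^*/\mathcal R$ is onto at every point. Put $\dot\gamma=(\nabla_X\omega)(u,\cdot,\cdot,\cdot)$, which kills $\mathcal R$. Lemma \ref{bianchi} with $U'=X$ gives
\[\dot\gamma(\mu U,\cdot,\cdot)=-2\gamma(\beta(X,U),\cdot,\cdot).\]
As $\dot\gamma$ is alternating, $\mu U\mapsto\beta(X,U)$ defines an operator $T$ on $\K^*/\ker\gamma$ with $\gamma(Ta,b,c)=\gamma(a,Tb,c)$.

Along the great circle of the panel in direction $X$, the map $\mu$ becomes $\cos s\,\mu+\sin s\,\beta(X,\cdot)$, and it remains onto. So $T$ has no real eigenvalue, and $\dim\K^*/\ker\gamma$ is even. A nonzero three-form has rank $3$ or at least $5$, so this dimension is $6$. Some polynomial $I$ in $T$ satisfies $I^2=-1$. Then $\gamma(Ia,b,c)=\gamma(a,Ib,c)$, which is the claim.
\end{proof}

The same holds for $e_1$ and $e_2$ in place of $e_3$.

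Isoparametric hypersurfaces with four principal curvatures and a multiplicity $1$ or $2$ are homogeneous \cite{Ta,OT}. So for $\Psi=\{e_1,e_2,(e_1\pm e_2)/\sqrt2\}$ the slice is the space of real $2\times7$ or complex $2\times3$ matrices, with $\fa\cap e_3^\perp$ as the real diagonal. We denote conjugation by $*$.

The vectors $a\in A_{12}$ and $b\in B_{12}$ have entries $(a,a^*)/\sqrt2$ and $(b,-b^*)/\sqrt2$ in the positions $(1,2),(2,1)$. The space $E_i$ consists of the vectors $c_i\in C_i$ supported in row $i$ beyond the second column and, in the complex case, the multiples of an imaginary diagonal unit $s_i$. With suitable signs of the $s_i$, the nonzero components of $\theta$ are
\begin{equation}\label{model}
\theta(a+b,c_1,c_2)=\alpha\Re\big((a+b)c_1^*c_2\big),\qquad\theta(a,b,s_i)=\alpha'\Im(a^*b),
\end{equation}
where $\alpha,\alpha'$ are nonzero constants and $c_1^*c_2$ is the Hermitian product.

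Put $\delta_{12}(a)=\bar a-\bar a'$, where $a'\in B_{12}$ has the same coordinate as $a$. Define $\delta_{13},\delta_{23}$ in the same way. Since $g_{12}(K,K)=\frac12(|K_{B_{12}}|^2-|K_{A_{12}}|^2)$, the form $g_{ij}$ vanishes on the annihilator of the image of $\delta_{ij}$.

\begin{prop}\label{115}
For the multiplicities $(1,1,5)$ we have $g_{ij}=0$ whenever $i\ne j$.
\end{prop}

\begin{proof}
Let $a,b$ have coordinate $1$, and let $\delta=\bar a-\bar b$. By Lemma \ref{var} and \eqref{model}, $\omega(a,b,E_i,\cdot)=0$ for $i=1,2$, and $\omega(\delta,E_1,E_2,\cdot)=0$.

On $F_0$, both $\bar E_1+\R\bar a$ and $\bar E_2+\R\bar a$ are hyperplanes. A form whose kernel contains a hyperplane vanishes if its degree is at least two. This gives in turn $\omega(a,b,\cdot,\cdot)=0$, then $\omega(\delta,E_1,\cdot,\cdot)=0$, and then $\omega(\delta,\cdot,\cdot,\cdot)=0$. By density, the span $\mathcal R$ of the three $\delta_{ij}$ lies in the kernel of $\omega$ everywhere.

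Up to a constant, $\delta=\beta(e_1,U)$, where $U$ is a matrix whose only entry is in position $(2,1)$. This matrix is constant along the $e_2$-panel, so $\delta$ is parallel along $e_2$-panels. By symmetry it is parallel along $e_1$-panels. Along $e_3$-panels both $a$ and $b$ are parallel, and hence so is $\delta$. Thus Lemma \ref{cx} applies to $\mathcal R$, for each $e_i$.

By Lemma \ref{ker}, there is a point of $F_0$ and an $X$ in some $E_i$ with $\gamma\ne0$. This persists for nearby points and vectors, and for all of them $\mathcal R\subset\R\bar X$. So $\mathcal R=0$ on an open set. Now apply Lemma \ref{cont}.
\end{proof}

\begin{prop}\label{223}
For the multiplicities $(2,2,3)$ we have $g_{ij}=0$ whenever $i\ne j$.
\end{prop}

\begin{proof}
By Lemma \ref{cont} and the action of $\W$, it suffices to find an open set on which one $\delta_{ij}$ vanishes. Suppose there is none.

Differentiate \eqref{model} along $\mathsf{SO}(2)^2\times\mathsf{SO}(3)^2$. By Lemma \ref{var}, there are $\lambda,\nu\in\K$ and $w_1,w_2\in\K\otimes\C$ such that
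\begin{align*}
\omega(a,b,s_i,\cdot)&=\alpha'\Re(a^*b)\,\lambda,\\
\omega(a,b,c_i,\cdot)&=\alpha'\Im(a^*b)\Re(w_i^*c_i),\\
\omega(a+b,c_1,c_2,\cdot)&=\alpha\Re\big(i(\nu a+(\nu+\lambda)b)c_1^*c_2\big),\\
\omega(a+b,s_1,c_2,\cdot)&=-\alpha\Re\big((a+b)w_1^*c_2\big),\\
\omega(a+b,c_1,s_2,\cdot)&=-\alpha\Re\big((a+b)c_1^*w_2\big),
\end{align*}
and $\omega(a+b,s_1,s_2,\cdot)=0$. Insert a fourth vector from $E_\Psi$ and use that $\omega$ is alternating. This shows:
\begin{itemize}
\item $\lambda$ vanishes on $E_\Psi$;
\item $\nu$ vanishes on $A_{12},B_{12},C_1,C_2$;
\item $w_j$ vanishes on $A_{12},B_{12},s_1,s_2$ and $C_{3-j}$, and $w_j(c_j)=\pm i\,\nu(s_j)c_j$.
\end{itemize}

\emph{Step 1: $\nu(s_1)=\nu(s_2)=0$.} Suppose that $\nu(s_1)\ne0$ at some point. Choose $c_1\neq0$ such that $\tau=\omega(s_1,c_1,\cdot,\cdot)$ vanishes on $A_{12}\times A_{12}$. This is one linear condition on $c_1$. The form $\tau$ pairs $A_{12}$ nondegenerately with $C_2$, so it is nondegenerate on $A_{12}\oplus C_2$. The vectors $\nu,\Re w_1,\Im w_1$ vanish on $A_{12}\oplus C_2$ and are independent on $E_1$. Hence they span $\K$ together with the vectors $\tau(U,\cdot)$, $U\in A_{12}\oplus C_2$.

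The image of $\delta_{12}$ annihilates all of these. For the first three this is clear. For $U\in C_2$ it follows from $\lambda(s_1)=0$. For $U\in A_{12}$ it follows from the choice of $c_1$ and from $\lambda(c_1)=0$. So $\delta_{12}=0$ on the open set where $\nu(s_1)\ne0$, contrary to our assumption. The same applies to $s_2$.

Consequently, for distinct roots $x,y,z\in\Psi$, the vector $\omega(X,Y,Z,\cdot)$ lies in $\K'=\K\cap E_{\Psi^c}$.

\emph{Step 2: these vectors vanish.} Work on the open dense part of $F_0$ where $\K'$ has locally constant rank. Let $K\ne0$ be a local section of $\K'$. Let $X\in E_x$ with $x\in\Psi$, and put $K'=\nabla_XK$. By \eqref{DJ},
\[J_{K'}\xi=D_X(J_K\xi)-x(\xi)J_KX,\]
and the first term on the right lies in $E_{\Psi^c}$. So $K'$ has no components in $\Psi\setminus\{x\}$, and $K'_x=-(J_KX)_x$. By \eqref{GT}, the elements of $\K$ without components in $\Psi\setminus\{x\}$ form a space of dimension at most two. This space contains $K$, and $K_x=0$. Hence the skew map $X\mapsto(J_KX)_x$ has rank at most one, so it vanishes.

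These maps are the algebraic operators $D^0_K$ on the $E_x$. So $D^0_K\theta=0$, and Lemma \ref{var} gives $g_{33}(K,\omega(X,Y,Z,\cdot))=0$. As $K\in\K'$ was arbitrary, $\omega(X,Y,Z,\cdot)=0$. By density this holds everywhere, and by symmetry it holds for all three subsystems of type $\CC_2$.

\emph{Step 3: $\omega=0$.} Work on $F_0$. For $a\in A_{12}$ and $Y\in E_1$, the kernel of $\tau=\omega(a,Y,\cdot,\cdot)$ contains the five-dimensional space $\bar E_2+\bar B_{12}$, by Step 2. Suppose that $\tau\ne0$. Then this space is the kernel, and it contains $\bar a$ and $\bar Y$. The same holds for all nearby $a,Y$, so the kernel is $\bar A_{12}+\bar E_1$.

By \eqref{GT}, $\omega(a,Y,a_1,a_2)\ne0$ for a basis $a_1,a_2$ of $A_{13}$. Thus $\omega(a_1,Y,\cdot,\cdot)$ is nonzero as well. By the same argument its kernel contains $\bar A_{13}$, which contradicts $\omega(a,Y,a_1,a_2)\ne0$.

So $\omega(A_{1j},E_1,\cdot,\cdot)=0$ for $j=2,3$. Since $\dim E_1=3$, \eqref{GT} shows that $\bar E_1$ lies in the kernel of $\omega$. The same holds for $\bar E_2$ and $\bar E_3$. By Lemma \ref{ker} and density, $\omega\equiv0$. This is the desired contradiction.
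\end{proof}

The following proposition completes the proof of Theorem \ref{alt}.

\begin{prop}
In both cases $g_{11}=g_{22}=g_{33}$.
\end{prop}

\begin{proof}
By Propositions \ref{115} and \ref{223}, and since $N=3\kappa$, the bundle $E$ is the orthogonal sum of the bundles $\K e_i$, and $E_i\subset\K e_i$. The map $\mu_i=\beta(e_i,\cdot)$ identifies $\K e_i$ with $\K^*$. This turns $\beta$ into a skew product $\beta_i$ on $\K^*$.

By Lemma \ref{cont} we may work on the open subset of $F_0$ where $\omega\ne0$. Apply Lemma \ref{cx} with $\mathcal R=0$. If a nonzero vector of some $\bar E_i$ were in the kernel of $\omega$, that lemma would put all three $\bar E_j$ in the kernel, contrary to Lemma \ref{ker}. So every nonzero $u\in\bar E_i$ gives a complex structure on $\K^*/\R u$, and $\beta_i(u,\cdot)$ has no real eigenvalue on this space.

Lemma \ref{bianchi}, with $c=\mu U=a$ and $\mu U'=b$, shows that $\pi=\beta_i$ satisfies
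\begin{equation}\label{dia}
\omega(a,b,\pi(a,u),\cdot)+\omega(a,u,\pi(a,b),\cdot)=0\qquad(u\in\bar E_i,\ a,b\in\K^*).
\end{equation}
We determine all skew products $\pi$ satisfying \eqref{dia}. By polarization, it holds whenever $\omega(a,b,\pi(a,b),\cdot)=0$ identically. One example is $(\ell\wedge1)(a,b)=\ell(a)b-\ell(b)a$, for $\ell\in\K$. For another, fix a local volume element, put $\tau=\omega(a,b,\cdot,\cdot)$, and define
\[(a\times b)(K)\operatorname{vol}=K\wedge\tau\wedge\omega .\]
Up to sign, $\omega(a,b,a\times b,e)\operatorname{vol}=\iota_e\tau\wedge\tau\wedge\omega$. Contracting with $a$ and $b$ gives a multiple of $\iota_e(\tau^3)$. This is zero because $\tau$ has rank at most four. So $\times$ satisfies \eqref{dia} too. For $u$ as above, $u\times\cdot$ is a nonzero real multiple of the complex structure on $\K^*/\R u$. This is because $\iota_b\gamma\wedge\gamma$ is a nonzero multiple of the contraction of the volume form with $ib$, when $\gamma$ is the real part of a complex volume form.

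Now let $\pi$ satisfy \eqref{dia}, and fix a nonzero $u\in\bar E_i$. Taking $b=u$ shows that $\pi(u,a)\in\C a$ modulo $u$, for all $a$. So $\pi(u,\cdot)$ is a complex scalar modulo $u$. After subtracting a multiple of $\times$ and some $\ell\wedge1$, we have $\pi(u,\cdot)=0$. Then \eqref{dia} gives $\pi(a,b)\in\C a\cap\C b$ modulo $u$, so $\pi$ takes values in $\R u$.

Take $u'\in\bar E_i$ independent of $u$. Modulo $u'$, the vector $\pi(u',a)\in\R u$ lies in the complex line of $a$. Taking $a$ generic shows that $\pi(u',\cdot)=0$. So $\pi$ also takes values in $\R u'$, and $\pi=0$.

We conclude that $\beta_i=\lambda_i\times+\,\ell_i\wedge1$, with $\lambda_i\ne0$. In particular
\[\beta_1=\lambda\beta_2+\ell\wedge1\]
for a smooth function $\lambda$ and a smooth section $\ell$. Differentiate this along $X\in E_3$, with $u=\bar X\ne0$. The bundles $\K e_1,\K e_2$ and the maps $\mu_1,\mu_2$ are parallel along $e_3$-panels. So \eqref{DJ} and Proposition \ref{form} give
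\[(\nabla_X\beta_1)(a,b)(K)=\omega(u,g_{22}K,a,b),\qquad(\nabla_X\beta_2)(a,b)(K)=\omega(u,g_{11}K,a,b).\]
Hence
\[\omega\big(u,(g_{22}-\lambda g_{11})K,a,b\big)=(\dot\lambda\beta_2+\dot\ell\wedge1)(a,b)(K).\]
For $a=u$ the left side vanishes. Since $\beta_2(u,\cdot)$ is not a real scalar modulo $u$, we get $\dot\lambda=0$, and then $\dot\ell=0$. So $g_{22}-\lambda g_{11}$ takes values in $\R u$ for every nonzero $u\in\bar E_3$. Therefore $g_{22}=\lambda g_{11}$.

Finally, $g_{12}=0$ implies $\bar A_{12}=\bar B_{12}$. Choose $a\in A_{12}$ and $b\in B_{12}$ with $\bar a=\bar b\ne0$. Then
\[0=\ip ab=\sum_ig_{ii}^{-1}(\mu_ia,\mu_ib)=\tfrac12\big(g_{11}^{-1}-g_{22}^{-1}\big)(\bar a,\bar a).\]
So $\lambda=1$. In the same way $g_{11}=g_{33}$.
\end{proof}

\end{document}
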